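\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks=true]{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}
\DeclareMathOperator*{\esslimsup}{ess\,lim\,sup}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Derivatives of every order]{Zeros of random polynomials and their derivatives of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_n$ have $n$ i.i.d.\ zeros with an arbitrary law $\mu$ on $\C$. We prove that almost surely, whenever $k_n/n\to t\in[0,1)$, the empirical measure of the zeros of $P_n^{(k_n)}$ converges to a deterministic measure $\mu_t$. The potential of $\mu_t$ is given by a minimax formula over loops, and it solves the equation predicted for the flow of zeros under differentiation. No symmetry, regularity or moment condition is imposed on $\mu$. The same limit holds for independent zeros with different laws, for deterministic polynomials with $o(n)$ distinct zeros, and for 2D Coulomb gases, including the Ginibre ensemble. The endpoint $t=1$ is settled under a first moment condition, which is necessary.
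\end{abstract}

\maketitle

\section{Introduction}

By the Gauss--Lucas theorem, differentiation keeps the zeros of a polynomial inside their convex hull. Their distribution inside the hull is a more delicate matter. It is not determined by the limiting distribution of the original zeros: those of $z^n-1$ equidistribute on the unit circle, and a single derivative sends all of them to the origin. One expects a little randomness to remove such examples.

Pemantle and Rivin \cite{PR} proposed the model in which the zeros of $P_n$ are i.i.d.\ with law $\mu$. Kabluchko \cite{K} proved, for every $\mu$, that the empirical measure of the zeros of $P_n'$ tends to $\mu$ in probability. Byun, Lee and Reddy \cite[Theorem 1.1]{BLR} extended this to $P_n^{(k)}$ for fixed $k$, and also treated zeros with two-point laws and 2D Coulomb gases. Almost sure versions are due to Angst, Malicet and Poly \cite{AMP} and to Michelen and Vu \cite{MV2}. Orders up to $\log n/(5\log\log n)$ were reached in \cite{MV1}, and orders $o(n/\log n)$, for a large class of laws, in \cite{ANP}. Zhu \cite{Z} then obtained almost sure convergence to $\mu$ for all $\mu$ and all $k=o(n)$.

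When $k\sim tn$ with $t>0$, the zeros move by a macroscopic distance. For real zeros the limit is a rescaled free convolution power of $\mu$, see \cite{HK}. For rotationally invariant $\mu$ it was predicted by O'Rourke and Steinerberger \cite{OS} and by Hoskins and Kabluchko \cite{HK}. This prediction was recently proved by O'Rourke \cite{O}, in probability and under a logarithmic moment condition, and by Jalowy \cite{J}, almost surely and under a stronger moment condition. Jalowy also covers some non-symmetric laws, subject to a uniqueness condition for a self-consistent equation. Polynomials with a fixed finite set of zeros of growing multiplicities were studied with contour methods by B{\o}gvad, H\"agg and Shapiro \cite{BHS} and by H\"agg and Shapiro \cite{HS}; for these we claim nothing new. For a general law, even the existence of a limit is left open in \cite{O}, as are the removal of the moment condition and the case of characteristic polynomials of random matrices.

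The main goal of this paper is to find the limit for every $\mu$ and every $t<1$ (Theorem~\ref{t:iid}), and to prove that it satisfies the expected evolution equation (Theorem~\ref{t:pde}). A further goal is to show that the limit does not depend on the i.i.d.\ structure (Theorems~\ref{t:ind}, \ref{t:det} and~\ref{t:gas}).

\subsection{Symbols and notation}
We write $D(a,r)$ for the closed disk with center $a$ and radius $r$, and $\D_r=D(0,r)$. The empirical probability measure of the zeros of $P$, counted with multiplicity, is $\M(P)$, and $[w^\ell]P$ is the coefficient of $w^\ell$ in $P$. Convergence of measures is weak convergence. For a finite measure $\nu$ on $\C$ put
\[
U_\nu(w):=\int\log\frac{|w-x|}{1+|x|}\,d\nu(x).
\]
Thanks to the denominator, no moment is needed: $U_\nu$ is subharmonic, $\Delta U_\nu=2\pi\nu$, and $U_\nu(w)\le\nu(\C)\log(1+|w|)$. A \emph{loop around $z$} is a Jordan curve with $z$ in its interior.

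\begin{definition}[The flow of $\mu$]
For a probability measure $\mu$ on $\C$ and $0\le t<1$, let
\begin{equation}\label{e:V}
V_t(z)=V_t^\mu(z):=\inf_{\gamma}\,\max_{w\in\gamma}\big(U_\mu(w)-t\log|w-z|\big),
\qquad \mu_t:=\frac{\Delta V_t}{2\pi(1-t)},
\end{equation}
where $\gamma$ runs over the loops around $z$ and $\Delta$ is the distributional Laplacian. A sequence of polynomials $P_n$ of degree $n$ \emph{follows the flow of $\mu$} if
\[
\M\big(P_n^{(k_n)}\big)\to\mu_t\quad\text{for every $t\in[0,1)$ and every sequence with } k_n/n\to t .
\]
\end{definition}

The function $V_t$ is upper semicontinuous, because the maximum over a fixed loop is continuous in $z$ inside the loop. The maximum principle and the upper semicontinuity of $U_\mu$ give $V_0=U_\mu$, so $\mu_0=\mu$.

\subsection{Results}
We begin with i.i.d.\ zeros.

\begin{thm}\label{t:iid}
Let $\mu$ be any probability measure on $\C$, let $X_1,X_2,\dots$ be i.i.d.\ with law $\mu$, and let $P_n(z)=(z-X_1)\cdots(z-X_n)$.
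\begin{enumerate}[\rm(a)]
\item For every $t\in[0,1)$, $V_t$ is locally integrable and $\mu_t$ is a probability measure. Almost surely, $(P_n)$ follows the flow of $\mu$.
\item If $\E|X_1|<\infty$, then almost surely $\M(P_n^{(k_n)})\to\delta_{\E X_1}$ for every sequence with $k_n<n$ and $k_n/n\to1$.
\end{enumerate}
\end{thm}

The exceptional null set does not depend on $t$ or on $(k_n)$. The case $t=0$ contains \cite[Theorem 1.1]{BLR} and the theorem of \cite{Z}. The hypothesis in (b) is necessary, since the zero of $P_n^{(n-1)}$ is the sample mean, which almost surely diverges if $\E|X_1|=\infty$.

For radial laws we obtain the conjecture of \cite{HK} almost surely and without moment conditions.

\begin{cor}\label{c:rad}
Let $\mu$ be rotationally invariant, let $F^{-1}$ be the quantile function of $|X_1|$, and let $0<t<1$. Then the limit $\mu_t$ in Theorem~\ref{t:iid} is the law of $F^{-1}(\xi)(1-t/\xi)e^{i\Theta}$, where $\xi$ and $\Theta$ are independent and uniform on $(t,1)$ and $(0,2\pi)$.
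\end{cor}

Very little randomness is required. It is enough that most zeros can move by a distance which is not exponentially small.

\begin{thm}\label{t:ind}
For each $n$ let $X_{n,1},\dots,X_{n,n}$ be independent with laws $\omega_{n,1},\dots,\omega_{n,n}$, where $\frac1n\sum_j\omega_{n,j}\to\mu$. Suppose that for every $\eta>0$, all but $o(n)$ indices $j$ satisfy
\begin{equation}\label{e:nondeg}
\sup_{x\in\C}\omega_{n,j}\big(D(x,e^{-\eta n})\big)\le1-n^{-1/3}.
\end{equation}
Then almost surely the polynomials $P_n(z)=\prod_j(z-X_{n,j})$ follow the flow of $\mu$.
\end{thm}

For example, let $X_{n,j}$ be $a_{n,j}$ or $b_{n,j}$ with equal probability. The assumption $\sum_j\log_+(1/|a_{n,j}-b_{n,j}|)=o(n^2)$ of \cite[Theorem 1.4]{BLR} implies \eqref{e:nondeg} for all but $o(n)$ indices. Hence that theorem extends from fixed to linear orders, and its log-Ces\`aro boundedness hypothesis can be dropped.

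High multiplicities can replace randomness altogether.

\begin{thm}\label{t:det}
Let $P_n$ be deterministic polynomials of degree $n$ with $o(n)$ distinct zeros. If $\M(P_n)\to\mu$, then $(P_n)$ follows the flow of $\mu$.
\end{thm}

Next we allow the zeros to interact. The 2D Coulomb gas with parameter $\beta>0$ and potential $Q$ is the random vector $(\zeta_1,\dots,\zeta_n)\in\C^n$ with density proportional to
\[
\prod_{i<j}|\zeta_i-\zeta_j|^{2\beta}\,e^{-\beta n\sum_jQ(\zeta_j)},
\]
which we assume to be integrable.

\begin{thm}\label{t:gas}
Let $Q$ be the sum of a continuous function and a superharmonic function on $\C$, and let $P_n(z)=\prod_j(z-\zeta_j)$. If $\M(P_n)$ converges almost surely to a deterministic probability measure $\mu$, then almost surely $(P_n)$ follows the flow of $\mu$.
\end{thm}

For the potentials of \cite[Theorem 1.8]{BLR}, which concerns fixed $k$, the convergence of $\M(P_n)$ to the equilibrium measure is provided by \cite{CHM}. The case $\beta=1$, $Q(z)=|z|^2$ is the characteristic polynomial of the complex Ginibre matrix. There $\mu_t$ is the measure of Corollary~\ref{c:rad} with $F^{-1}(\xi)=\sqrt\xi$.

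Our last result concerns the limit itself. Let
\[
g_t(z):=(1-t)\int\frac{d\mu_t(x)}{z-x}.
\]

\begin{thm}\label{t:pde}
The map $(\mu,t)\mapsto\mu_t$ is continuous for $0\le t<1$. For every $\mu$, the function $\log|g_t(z)|$ is locally integrable on $(0,1)\times\C$, and in the sense of distributions
\begin{equation}\label{e:pde}
\partial_tV_t=\log\frac{|g_t|}{t},\qquad
\partial_t\big[(1-t)\mu_t\big]=\frac1{2\pi}\Delta\log|g_t| .
\end{equation}
\end{thm}

Where $g_t$ is smooth and nonzero, the second equation says that mass moves with velocity $-1/g_t$. This is the dynamics predicted in \cite{OS,HK,HHJK}. Away from the zeros, the corresponding equation for $g_t$ was established by Mart\'{\i}nez-Finkelshtein and Rakhmanov \cite{MR}.

\section{Outline of method}

As in \cite{K,BLR}, we work with logarithmic potentials. Let $P_n$ have zeros $x_1,\dots,x_n$, which may depend on $n$, and suppose that $\M(P_n)\to\mu$. In all deterministic statements, $n$ may run through any infinite set of integers. Put
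\[
p_n(w):=\prod_{j}\frac{w-x_j}{1+|x_j|},\qquad
c_{n,k}:=\frac{p_n^{(k)}}{k!},\qquad u_{n,k}:=\frac1n\log|c_{n,k}| .
\]
Since $\frac1{2\pi}\Delta u_{n,k}=(1-\frac kn)\M(P_n^{(k)})$, we want to show that $u_{n,k_n}\to V_t$. Cauchy's formula gives the upper bound. A failure of the lower bound forces a long block of Taylor coefficients to be too small, and we give this situation a name.

\begin{definition}[Gap]
Fix $z$ with $U_\mu(z)>-\infty$, and fix $s\in(0,1)$, $\eta>0$ and $L\ge1$. Write $\tau:=e^{-\eta n}$. We say that $P_n$ has a \emph{gap} with parameters $(z,s,\eta,L)$ if
\[
|c_{n,\lfloor sn\rfloor+\ell}(z)|\le\tau^{12}L^\ell e^{nV_s(z)}\qquad\text{for all }\ell\ge0 .
\]
\end{definition}

\begin{prop}\label{p:crit}
Suppose that $\M(P_n)\to\mu$ and that, for a.e.\ $z$ and all rational $s,\eta,L$, only finitely many $P_n$ have a gap. If $k_n/n\to t\in[0,1)$, then $u_{n,k_n}\to V_t$ in $L^1_\loc(\C)$, $\mu_t$ is a probability measure, and $\M(P_n^{(k_n)})\to\mu_t$.
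\end{prop}

This is proved in Section~\ref{s:crit}. For random zeros, having a gap is jointly measurable in $z$ and the zeros. By Fubini's theorem it therefore suffices to fix $(z,s,\eta,L)$ and to prove that almost surely only finitely many $P_n$ have a gap.

Gaps are excluded in two steps. The first is deterministic and rests on the identity \eqref{e:key}: a polynomial with a gap has many distinct zeros, the removal of any one of which destroys the gap. The second shows that such zeros can be located, with exponential accuracy, from the remaining ones. For random zeros this is unlikely.

The passage to a block of small coefficients, and the evaluation of a truncated Taylor series at the zeros, were used by Zhu \cite{Z} for $k=o(n)$. Removing one zero is the basis of the method of Jalowy \cite{J}. The radial case of \eqref{e:V}, in which circles suffice, appears in \cite{O}.

We shall use three standard facts. The first is the compactness theorem for subharmonic functions, together with Hartogs' lemma.

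\begin{lem}[{\cite[Theorem 4.1.9]{H}}]\label{l:H}
Let $u_n$ be subharmonic on $\C$ and locally uniformly bounded above. Either $u_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_\loc$ to a subharmonic function. If $u_n\to u$ in $L^1_\loc$ with $u$ subharmonic, then
$\limsup_n\max_K(u_n-f)\le\max_K(u-f)$
for every compact $K$ and every continuous $f$ on $K$.
\end{lem}

Secondly, if finite measures $\nu_n$ converge to $\mu$, then $\int f\,d\nu_n\to\int f\,d\mu$ in norm for every bounded continuous map $f$ from $\C$ to a Banach space (use tightness and a partition of unity). Taking the space $L^1(\D_R)$, we see that $U_{\nu_n}\to U_\mu$ in $L^1_\loc$, and likewise for the Cauchy transforms.

Thirdly, if a compact set $K\not\ni z$ separates $z$ from $\infty$, then every neighborhood of $K$ contains a smooth loop around $z$. As $U_\mu$ is upper semicontinuous, smooth loops suffice in \eqref{e:V}, and for every such $K$
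\begin{equation}\label{e:sep}
V_t(z)\le\max_{w\in K}\big(U_\mu(w)-t\log|w-z|\big).
\end{equation}

\section{Controlling large values of $c_{n,k}$ and tightness}

In the next two lemmas, $\M(P_n)\to\mu$ and $k=k_n$ satisfies $k/n\to t\in[0,1)$.

\begin{lem}\label{l:upper}
For every $z$ we have $\limsup_n u_{n,k}(z)\le V_t(z)$. This remains true if one factor, chosen arbitrarily for each $n$, is omitted from $p_n$.
\end{lem}

\begin{proof}
In both cases $\frac1n\log|p_n|\to U_\mu$ in $L^1_\loc$. For a smooth loop $\gamma$ around $z$,
\[
c_{n,k}(z)=\frac1{2\pi i}\oint_\gamma\frac{p_n(w)}{(w-z)^{k+1}}\,dw .
\]
Apply Lemma~\ref{l:H} with $K=\gamma$ and $f(w)=t\log|w-z|$, and take the infimum over $\gamma$.
\end{proof}

\begin{lem}\label{l:tight}
Every subsequence of $(u_{n,k})$ has a further subsequence converging in $L^1_\loc$ to a function $U_\sigma+\mathrm{const}$, where $\sigma$ is a measure of mass $1-t$.
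\end{lem}

\begin{proof}
Expanding the product $p_n(z+w)$ in powers of $w$ gives
\begin{equation}\label{e:l1}
\sum_\ell|c_{n,\ell}(z)|\le\prod_j\frac{1+|z-x_j|}{1+|x_j|}\le(1+|z|)^n .
\end{equation}
Thus $u_{n,k}(z)\le\log(1+|z|)$, and $p_n=\sum a_jw^j$ with $\sum|a_j|\le1$. Since $c_{n,k}(z)=\sum_{j\ge k}\binom jk a_jz^{j-k}$, Cauchy's estimates show that for $R\ge1$
\[
\max_{|w|=R}|p_n|\le R^k\Big(1+(n+1)\max_{|z|=R}|c_{n,k}|\Big).
\]
By Jensen's formula the left side is at least $e^{nN(R)+o(n)}$, where
\[
N(R):=\int\log\frac{\max(R,|x|)}{1+|x|}\,d\mu(x).
\]
By dominated convergence, $N(R)/\log R\to1$ as $R\to\infty$. Hence for all large $R$
\[
\liminf_n\max_{|z|=R}u_{n,k}\ge N(R)-t\log R>0 .
\]
Lemma~\ref{l:H} now yields a subsequential limit $u$, with $\max_{|z|=R}u\ge N(R)-t\log R$. The measure $\sigma=\Delta u/2\pi$ is the vague limit of $(1-\frac kn)\M(P_n^{(k)})$, so $\sigma(\C)\le1-t$. The function $u-U_\sigma$ is harmonic, and the mean of its positive part over $|z|=R$ is $O(\log R)$. It is therefore constant. So $N(R)-t\log R\le\sigma(\C)\log(1+R)+O(1)$, and $\sigma(\C)\ge1-t$.
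\end{proof}

At the endpoint $t=1$ an upper bound is all that is needed.

\begin{proof}[Proof of Theorem~\ref{t:iid}(b)]
We may assume $\E X_1=0$. Put $d=n-k_n=o(n)$, and let $R_n$ be the monic multiple of $P_n^{(k_n)}$. Then
\[
\binom nd R_n(z)=[\xi^d]\prod_j\big(1+\xi(z-X_j)\big).
\]
Fix a rational $\eps\in(0,1)$, and take $|z|=\eps$ and $|\xi|=d/(n\eps)$, which tends to $0$. From $\log|1+v|\le\operatorname{Re}v+2|v|\min(1,|v|)$, the logarithm of the modulus of the product is at most
\[
\frac d\eps\Big(\eps+\Big|\frac1n\sum_jX_j\Big|+\frac2n\sum_j(\eps+|X_j|)\min\big(1,|\xi|(\eps+|X_j|)\big)\Big).
\]
Apply the strong law of large numbers, with $|\xi|$ bounded by an arbitrarily small rational constant. It shows that this expression is $d(1+o(1))$, on an event of probability one that does not depend on $(k_n)$. Since $\binom nd\ge(n/d)^d$, Cauchy's estimate gives $|R_n|\le(e^2\eps)^d$ on $|z|=\eps$ for large $n$. By Jensen's formula, $\int\log_+(|x|/\eps)\,d\M(R_n)(x)\le2$. So the mass of $\M(R_n)$ outside $\D_{\sqrt\eps}$ is eventually at most $4/\log(1/\eps)$. Let $\eps\to0$.
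\end{proof}

\section{Controlling small values of $c_{n,k}$}

\subsection{Proof of Proposition~\ref{p:crit}}\label{s:crit}
The potential $U_\mu$ may be very irregular. We bound it from below on circles by means of
\[
\lambda_a(\rho):=\int\log\frac{\big||x-a|-\rho\big|}{1+|x|}\,d\mu(x),\qquad a\in\C,\ \rho>0 .
\]

\begin{lem}\label{l:circ}
Let $a\in\C$, and let $\nu_n\to\mu$ be finite measures. Along a subsequence,
\[
\liminf_n\min_{|w-a|=\rho}U_{\nu_n}(w)\ge\lambda_a(\rho)\qquad\text{for a.e. }\rho>0,
\]
where the minimum is read as an infimum if it is not attained. Moreover,
\[
\esslimsup_{\rho\to0}\lambda_a(\rho)\ge U_\mu(a),\qquad
\esslimsup_{\rho\to\infty}\frac{\lambda_a(\rho)}{\log\rho}\ge1 .
\]
\end{lem}

\begin{proof}
On the circle $|w-a|=\rho$ we have $|w-x|\ge\big||x-a|-\rho\big|$. So $U_{\nu_n}$ is bounded below there by the integral defining $\lambda_a(\rho)$, with $\nu_n$ in place of $\mu$. As a function of $x$, the integrand is a bounded continuous map into $L^1((0,R),d\rho)$ for each $R$. These integrals therefore converge to $\lambda_a$ in $L^1(0,R)$, and a.e.\ along a subsequence.

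The function $b\mapsto\int_1^2\log|b-\rho|\,d\rho$ is continuous on $[0,\infty)$ and equals $\log b+O(1/b)$ at infinity. By scaling, there is an absolute constant $C$ with
\[
\frac1\delta\int_\delta^{2\delta}\lambda_a(\rho)\,d\rho\ge
\int\Big[\log\frac{\max(|x-a|,\delta)}{1+|x|}-C\min\Big(1,\frac\delta{|x-a|}\Big)\Big]d\mu(x).
\]
If $U_\mu(a)>-\infty$, then $\mu(\{a\})=0$, and the right side is at least $U_\mu(a)-o(1)$ as $\delta\to0$. As $\delta\to\infty$ it equals $N(\delta)+O(1)=(1+o(1))\log\delta$.
\end{proof}

\begin{lem}\label{l:lip}
Given $r>0$ and $s_0\in(0,1)$, there is $R>r+1$ such that
\begin{equation}\label{e:lip}
V_s(z)\ge V_t(z)-(s-t)\log(2R)\qquad(|z|\le r,\ 0\le t\le s\le s_0).
\end{equation}
If probability measures $\nu_m$ converge to $\mu$, then along a subsequence one value of $R$ serves for all the functions $V^{\nu_m}$.
\end{lem}

\begin{proof}
Put $\Phi(w)=U_\mu(w)-s\log|w-z|$ and $M=\log(r+2)$, so that $\Phi\le M$ on $|w-z|=1$. By Lemma~\ref{l:circ} there is $R>r+1$ with $U_\mu\ge s_0\log(2R)+M+1$ on $|w|=R$. Then $\Phi\ge M+1$ on that circle.

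In the definition of $V_s(z)$ we need only consider loops on which $\Phi<M+1$. Such a loop misses $|w|=R$. It cannot lie outside this circle, by the maximum principle in the region between the loop and $|w-z|=1$. So it lies in $\D_R$, where $|w-z|\le2R$, and \eqref{e:lip} follows. Lemma~\ref{l:circ} allows the same choice of $R$ for all $\nu_m$ in a subsequence.
\end{proof}

Taking $t=0$, we see that $V_s(z)$ is finite whenever $U_\mu(z)>-\infty$.

\begin{proof}[Proof of Proposition~\ref{p:crit}]
Let $u$ be a subsequential limit as in Lemma~\ref{l:tight}. It suffices to prove that $u=V_t$ a.e. Indeed, $\mu_t$ is then a probability measure and the vague limit of $\M(P_n^{(k_n)})$, hence also its weak limit.

Lemma~\ref{l:upper} gives $u\le V_t$ a.e. Suppose that $U_\mu(z)>-\infty$ and $u(z)<V_t(z)$. By upper semicontinuity there are rational $\eta>0$ and $L\ge1$ with $u\le V_t(z)-14\eta$ on $D(z,1/L)$. By Lemma~\ref{l:H}, $|c_{n,k_n}|\le\tau^{13}e^{nV_t(z)}$ on this disk for large $n$ in the subsequence. Since $c_{n,k}^{(\ell)}/\ell!=\binom{k+\ell}{\ell}c_{n,k+\ell}$, Cauchy's estimates give
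\[
|c_{n,k_n+\ell}(z)|\le\tau^{13}L^\ell e^{nV_t(z)}\qquad(\ell\ge0).
\]
Take $R$ from Lemma~\ref{l:lip} with $r>|z|$ and $s_0>t$, and choose a rational $s\in(t,s_0)$ with $(s-t)\log(2RL)<\eta$. By \eqref{e:lip}, infinitely many $P_n$ have a gap with parameters $(z,s,\eta,L)$. By hypothesis this happens only for a null set of $z$.
\end{proof}

\subsection{Polynomials with a gap, and proof of Theorem~\ref{t:det}}\label{s:gap}
From here to the end of Section~\ref{s:gas}, the parameters $(z,s,\eta,L)$ are fixed and $n$ is large. Set
\[
k:=\lfloor sn\rfloor+4,\qquad V:=V_s(z),\qquad y_j:=x_j-z,
\]
\[
q(w):=e^{-nV}p_n(z+w)=\sum_\ell b_\ell w^\ell,\qquad
q_j(w):=\frac{q(w)}{w-y_j},\qquad d_j:=[w^{k-1}]q_j .
\]
In this notation a gap means that
\begin{equation}\label{e:gap}
|b_{k-4+\ell}|\le\tau^{12}L^\ell\qquad(\ell\ge0).
\end{equation}
Comparing coefficients in $q=(w-y_j)q_j$ gives
\begin{equation}\label{e:rec}
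[w^{\ell-1}]q_j=y_j\,[w^\ell]q_j+b_\ell .
\end{equation}
If $\M(P_n)\to\mu$, then only $o(n)$ indices have $|y_j|>n$, and the second part of Lemma~\ref{l:upper} shows that
\begin{equation}\label{e:dj}
\max_j|d_j|\le e^{o(n)} .
\end{equation}
We call the index $j$, or the zero $x_j$, \emph{influential} if $|d_j|\ge\tau$. The following proposition is the heart of the paper.

\begin{prop}\label{p:core}
Let $\M(P_n)\to\mu$. There is no infinite set of $n$ along which $P_n$ has a gap and its influential zeros can be covered by $o(n)$ disks of radius $4\tau$.
\end{prop}

\begin{proof}
Suppose there is such a set. We let $n$ run through it and pass to subsequences freely. We shall construct a separating set that violates \eqref{e:sep}.

\smallskip\noindent\emph{Step 1: an identity.}
Let
\[
B(w):=\sum_{\ell\ge k}b_\ell w^{\ell-k},\qquad h:=\frac{w^kB}{q},\qquad
S:=kB+wB'-wB\,\frac{q'}{q}.
\]
Differentiation gives $wh'=w^kS/q$. The function $1-h$ is a polynomial of degree less than $k$ divided by $q$. Hence $wh'=O(|w|^{k-1-n})$ and $S=O(1/|w|)$ at infinity. Also $q'/q=\sum_j(w-y_j)^{-1}$, and iterating \eqref{e:rec} shows that $B(y_j)=d_j$. A rational function vanishing at infinity is the sum of its principal parts, so
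\begin{equation}\label{e:key}
wh'(w)\,\frac{q(w)}{w^k}=S(w)=-\sum_{j=1}^n\frac{y_jd_j}{w-y_j}.
\end{equation}

\smallskip\noindent\emph{Step 2: a loop on which $h'$ is not small.}
Since $U_\mu(z)>-\infty$ and $0<s<1$, Lemma~\ref{l:circ} shows that $\lambda_z(\rho)-s\log\rho$ is essentially unbounded above both as $\rho\to0$ and as $\rho\to\infty$. By \eqref{e:l1}, $\sum|b_\ell|\le e^{O(n)}$. So, by the same lemma, there are fixed radii $r_0<1<R_0$ such that along a subsequence
\[
|q(w)/w^k|\ge4\sum_\ell|b_\ell|\qquad\text{for }|w|=r_0\text{ and for }|w|=R_0 .
\]
Consequently $|h|\le\frac14$ on $|w|=r_0$, and $|1-h|\le\frac14$ on $|w|=R_0$.

Thus $h$ is a nonconstant rational function of degree at most $n$, and it has at most $2n-2$ critical values. Choose an open subinterval of $(\frac14,\frac34)$, of length $1/(4n)$, that contains the modulus of no critical value. Let $v$ be its midpoint. The set $\{r_0<|w|<R_0:|h(w)|=v\}$ is a compact regular level set, hence a finite union of disjoint Jordan curves. It separates $0$ from $\infty$, so one of these curves, say $\gamma_n$, is a loop around $0$.

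Let $w\in\gamma_n$. The open disk of radius $1/(8n)$ about $h(w)$ contains no critical value, so the branch of $h^{-1}$ sending $h(w)$ to $w$ extends to it. The image of this branch is connected and misses both circles, and therefore lies in $\D_{R_0}$. Cauchy's estimate gives $1/|h'(w)|\le8nR_0$. By \eqref{e:key},
\begin{equation}\label{e:loop}
|q(w)/w^k|\le\frac{8nR_0}{r_0}\,|S(w)|\qquad(w\in\gamma_n).
\end{equation}

\smallskip\noindent\emph{Step 3: $S$ is small.}
If $|y_j|>n$, put $a_j=y_j$. For every other influential $j$, let $z+a_j$ be the center of a covering disk that contains $x_j$. The points $a_j$ so defined form a set $\mathcal A$ with $o(n)$ elements. Summing over these two kinds of indices only, put
\[
\tilde S(w):=-\sum_j\frac{y_jd_j}{w-a_j},\qquad
G(w):=\prod_{a\in\mathcal A}\frac{w-a}{1+|z+a|}.
\]
Then $G\tilde S$ is a polynomial of degree $o(n)$, and $|G|\le e^{o(n)}$ on $\D_{R_0}$.

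Let $E_n$ be the union of the disks of radius $n^{-3}$ about the points $y_j$ and the points of $\mathcal A$. Outside $E_n$, each term of $S$ that was omitted is at most $n^4\tau$, and each term whose pole was moved changes by at most $4n^7|d_j|\tau$. By \eqref{e:dj},
\begin{equation}\label{e:approx}
|S-\tilde S|\le\tau e^{o(n)}\qquad\text{outside }E_n .
\end{equation}
Choose a circle centered at $0$, with radius between $1/(4L)$ and $1/(2L)$, that misses $E_n$. On it $|q'/q|\le n^4$, and $|B|+|B'|=O(\tau^{12})$ by \eqref{e:gap}. The definition of $S$ and \eqref{e:approx} show that $|G\tilde S|\le\tau e^{o(n)}$ on this circle. The maximum on $\D_{R_0}$ of a polynomial of degree $m$ is at most $(4LR_0)^m$ times its maximum on the circle. Hence $|G\tilde S|\le\tau e^{o(n)}$ on all of $\D_{R_0}$.

Combining this with \eqref{e:loop} and \eqref{e:approx}, we get $|Gq/w^k|\le\tau e^{o(n)}$ on $\gamma_n\setminus E_n$. Put $\nu_n:=\M(P_n)+\frac1n\sum_{a\in\mathcal A}\delta_{z+a}$. Then $\nu_n\to\mu$, and the last bound reads
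\begin{equation}\label{e:low}
U_{\nu_n}(z+w)-s\log|w|\le V-\eta+o(1)\qquad\text{uniformly for }w\in\gamma_n\setminus E_n .
\end{equation}

\smallskip\noindent\emph{Step 4: passage to the limit.}
Along a subsequence, $\gamma_n$ converges in the Hausdorff metric to a compact set $\Gamma\subset\{r_0\le|w|\le R_0\}$. Every path from $0$ to $\infty$ meets each $\gamma_n$, and hence meets $\Gamma$. So $z+\Gamma$ separates $z$ from $\infty$.

Fix $w_0\in\Gamma$ and consider the circles $|w-w_0|=\rho$ with $0<\rho<r_0$. Each of them meets $\gamma_n$ for large $n$, because $\gamma_n$ surrounds $0$ and has points tending to $w_0$. The radii $\rho$ for which the circle meets $E_n$ form a set of measure $O(n^{-2})$. By the Borel--Cantelli lemma, almost every circle misses $E_n$ for large $n$. Now \eqref{e:low} and Lemma~\ref{l:circ} give
\[
\lambda_{z+w_0}(\rho)\le V-\eta+s\log(|w_0|+\rho)\qquad\text{for a.e. }\rho\in(0,r_0).
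\]
Letting $\rho\to0$ and using Lemma~\ref{l:circ} again, we obtain $U_\mu(z+w_0)-s\log|w_0|\le V-\eta$. This holds for every $w_0\in\Gamma$, so \eqref{e:sep} yields $V\le V-\eta$. As $V$ is finite, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:det}]
All the zeros are covered by $o(n)$ disks of radius $4\tau$. By Proposition~\ref{p:core}, the hypothesis of Proposition~\ref{p:crit} holds.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ind} and Theorem~\ref{t:iid}(a)}
Suppose that two influential zeros of a polynomial with a gap are moved. We show that their old positions can be read off from the new polynomial. The tool is Prony's classical method for recovering a sum of two geometric progressions from four terms. We move two zeros rather than one in order to obtain summable probabilities.

For $\mathbf x'\in\C^n$ write $y_m'=x_m'-z$, and put
\[
e_\ell:=[w^{k-1-\ell}]\prod_{m=1}^n(w-y_m'),\qquad
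H(y):=(e_1-ye_0)(e_3-ye_2)-(e_2-ye_1)^2 .
\]
Let $Z(\mathbf x'):=\{z+y:H(y)=0\}$ if $\deg H=2$, and $Z(\mathbf x'):=\emptyset$ otherwise. This set has at most two points. It does not change if all $e_\ell$ are multiplied by the same nonzero constant.

\begin{lem}\label{l:prony}
The following holds for $n\ge n_0(s,\eta,L)$. Suppose that $P_n$ has a gap and that
\begin{equation}\label{e:pair}
\tau\le|d_i|,|d_j|\le\tau^{-1},\qquad|y_i|,|y_j|\le n,\qquad|x_i-x_j|\ge\tau .
\end{equation}
Let $\mathbf x'$ be obtained from $(x_1,\dots,x_n)$ by replacing $x_i$ and $x_j$ with any points $x_i',x_j'$ outside $D(x_i,\tau)\cup D(x_j,\tau)$. Then $x_i$ and $x_j$ are within distance $\tau$ of $Z(\mathbf x')$.
\end{lem}

\begin{proof}
We write $O^*(\cdot)$ for a bound up to a factor $Cn^C$ with $C=C(L)$. Let
\[
\kappa=\frac1{(1+|y_i'|)(1+|y_j'|)},\qquad f(w)=\kappa(w-y_i')(w-y_j').
\]
Both $|f(y_i)|$ and $|f(y_j)|$ lie between $\tau^2/(n+2)^2$ and $(n+1)^2$. We may compute the $e_\ell$ from the polynomial
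\[
\frac{q\,f}{(w-y_i)(w-y_j)}=\kappa q+\alpha_iq_i+\alpha_jq_j,\qquad
\alpha_i=\frac{f(y_i)}{y_i-y_j},\quad\alpha_j=\frac{f(y_j)}{y_j-y_i}.
\]
Here $\alpha_i,\alpha_j=O^*(\tau^{-1})$. By \eqref{e:gap} and \eqref{e:rec},
\[
e_\ell=\alpha_id_iy_i^\ell+\alpha_jd_jy_j^\ell+O^*(\tau^{11})\qquad(0\le\ell\le3),
\]
and the two main terms are $O^*(\tau^{-2})$. Without the error terms, $H(y)$ would equal
\[
\alpha_i\alpha_jd_id_j(y_i-y_j)^2(y-y_i)(y-y_j)=-f(y_i)f(y_j)\,d_id_j\,(y-y_i)(y-y_j),
\]
whose leading coefficient has modulus at least $\tau^6/(n+2)^4$. The error terms change each coefficient by $O^*(\tau^9)$. Therefore $\deg H=2$, and the product of the distances from $y_i$ to the two roots of $H$ is $O^*(\tau^3)$. This is at most $\tau^2$ for large $n$. The same applies to $y_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ind}]
By Hoeffding's inequality and the Borel--Cantelli lemma, $\M(P_n)\to\mu$ almost surely. Fix $(z,s,\eta,L)$ and drop the index $n$ from $X_{n,j}$ and $\omega_{n,j}$. Put $\theta=n^{-1/3}$ and $\Lambda=\sum_j\omega_j$, and let $I$ be the set of indices satisfying \eqref{e:nondeg}.

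Call a point $x$ \emph{light} if $\Lambda(D(x,2\tau))\le\log n$, and \emph{heavy} otherwise. A family of heavy points at mutual distances greater than $4\tau$ has at most $n/\log n$ members. So the heavy points are covered by at most $n/\log n$ disks of radius $4\tau$. Let $W(\mathbf x')$ be the set of light points within distance $\tau$ of $Z(\mathbf x')$. A disk of radius $\tau$ containing a light point has $\Lambda$-measure at most $\log n$, so
\begin{equation}\label{e:W}
\Lambda(W(\mathbf x'))\le2\log n\qquad\text{for all }\mathbf x'\in\C^n .
\end{equation}

For distinct $i,j\in I$, let $A_{ij}$ be the event that $P_n$ has a gap, \eqref{e:pair} holds, $X_i$ and $X_j$ are light, and
\begin{equation}\label{e:cross}
\omega_i(D(X_j,\tau))\le\theta/2,\qquad\omega_j(D(X_i,\tau))\le\theta/2 .
\end{equation}
Let $\mathbf X'$ be obtained from $\mathbf X=(X_1,\dots,X_n)$ by replacing $X_i$ and $X_j$ with independent copies. Given $\mathbf X$, on the event $A_{ij}$, both copies avoid $D(X_i,\tau)\cup D(X_j,\tau)$ with probability at least $\theta^2/4$, by \eqref{e:nondeg} and \eqref{e:cross}. In that case $X_i,X_j\in W(\mathbf X')$ by Lemma~\ref{l:prony}. The vector $\mathbf X'$ is independent of $(X_i,X_j)$ and has the same law as $\mathbf X$. Therefore
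\[
\frac{\theta^2}4\,\P(A_{ij})\le\P\big(X_i,X_j\in W(\mathbf X')\big)
=\E\big[\omega_i(W(\mathbf X))\,\omega_j(W(\mathbf X))\big].
\]
Let $Y_n$ be the number of ordered pairs $(i,j)$ for which $A_{ij}$ occurs. Summing over $i,j$ and using \eqref{e:W}, we get $\E Y_n\le16\,n^{2/3}\log^2n$. Hence
\[
\P(Y_n\ge n^{7/4})\le16\,n^{-13/12}\log^2n ,
\]
which is summable.

Fix an outcome for which $\M(P_n)\to\mu$ and $Y_n<n^{7/4}$ eventually. Let $n$ be large and suppose that $P_n$ has a gap. By \eqref{e:dj}, $|d_j|\le\tau^{-1}$ for all $j$. Let $J$ be the set of influential $j\in I$ such that $X_j$ is light and $|y_j|\le n$. Choose a maximal subset of $J$ whose zeros are at mutual distances at least $\tau$, and let $m$ be its size. For each $j\in J$, at most $2\theta^{-1}\log n$ indices $i$ have $\omega_i(D(X_j,\tau))>\theta/2$, because $X_j$ is light. It follows that
\[
m(m-1)-4m\,n^{1/3}\log n\le Y_n<n^{7/4},
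\]
so $m=O(n^{7/8})$. The zeros indexed by $J$ are covered by $m$ disks of radius $\tau$. Any other influential zero is heavy, or is one of the $o(n)$ zeros with $j\notin I$ or $|y_j|>n$. So all influential zeros are covered by $o(n)$ disks of radius $4\tau$. By Proposition~\ref{p:core}, only finitely many $P_n$ have a gap. Proposition~\ref{p:crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iid}(a)]
If $\mu$ is a point mass, apply Theorem~\ref{t:det}. Otherwise its support has two points, and every sufficiently small disk misses a fixed neighborhood of one of them. So \eqref{e:nondeg} holds for all $j$ when $n$ is large, and Theorem~\ref{t:ind} applies. In both cases the assertions about $V_t$ and $\mu_t$ come from Proposition~\ref{p:crit}.
\end{proof}

\section{Application to 2D Coulomb gases}\label{s:gas}

For the Coulomb gas it is enough to examine one zero at a time.

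\begin{proof}[Proof of Theorem~\ref{t:gas}]
Write $Q=Q_0+Q_1$ with $Q_0$ continuous and $Q_1$ superharmonic. Given the other particles, $\zeta_j$ has a density $\varrho=e^{-\beta nQ_0}f$, where
\[
\log f(x)=2\beta\sum_{i\ne j}\log|x-\zeta_i|-\beta nQ_1(x)+\mathrm{const}.
\]
This function is subharmonic, and hence so is $f$. Fix an integer $R$. For $x\in\D_R$, the submean inequality on $D(x,1/n)$ and $\int\varrho=1$ give
\begin{equation}\label{e:dens}
\varrho(x)\le\frac{n^2}\pi\exp\Big(\beta n\max_{x'\in D(x,1/n)}|Q_0(x')-Q_0(x)|\Big)\le e^{o(n)},
\end{equation}
uniformly in $x$ and in the other particles.

Fix $(z,s,\eta,L)$. If $P_n$ has a gap and $j$ is influential, then by \eqref{e:gap} and \eqref{e:rec}
\[
\Big|\,\zeta_j-z-\frac{[w^{k-2}]q_j}{[w^{k-1}]q_j}\Big|=\frac{|b_{k-1}|}{|d_j|}\le L^3\tau^{11}.
\]
The ratio on the left depends only on the particles other than $\zeta_j$. By \eqref{e:dens} and a union bound, the probability that $P_n$ has a gap and an influential zero in $\D_R$ is at most $\tau^{22}e^{o(n)}$. This is summable. So almost surely, for every $R$ and all large $n$ for which $P_n$ has a gap, the influential zeros lie outside $\D_R$. Since $\M(P_n)\to\mu$, their number is $o(n)$ along these $n$. Propositions~\ref{p:core} and~\ref{p:crit} now give the theorem.
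\end{proof}

\section{The limiting flow}

\begin{proof}[Proof of Theorem~\ref{t:pde}]
\emph{Step 1: continuity.}
Let $\nu_m\to\mu$ be probability measures and let $t_m\to t<1$. Each $\nu_m$ is the limiting zero distribution of some sequence of polynomials with $o(n)$ distinct zeros, and Proposition~\ref{p:crit} applies to every such sequence. We can therefore choose increasing degrees $n_m$ and polynomials $P_{n_m}$, with at most $n_m/m$ distinct zeros, such that $\M(P_{n_m})\to\mu$ and
\[
\big\|u_{n_m,\lfloor t_mn_m\rfloor}-V^{\nu_m}_{t_m}\big\|_{L^1(\D_m)}\le1/m .
\]
Proposition~\ref{p:crit} applies to this diagonal sequence too. Hence $V^{\nu_m}_{t_m}\to V_t^\mu$ in $L^1_\loc$. Taking Laplacians, we find that the probability measures $(\nu_m)_{t_m}$ converge to $\mu_t$.

\smallskip\noindent\emph{Step 2: finitely supported $\mu$.}
We claim that for $0<a<b<1$,
\begin{equation}\label{e:int}
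V_b(z)-V_a(z)=\int_a^b\log\frac{|g_t(z)|}t\,dt\qquad\text{for a.e. }z .
\end{equation}
Let $\Omega=(0,1)\times(\C\setminus\operatorname{supp}\mu)$ and $\Phi_{t,z}(w)=U_\mu(w)-t\log|w-z|$. For $(t,z)$ near a point $(t_0,z_0)\in\Omega$, the nearly optimal loops in \eqref{e:V} lie in a fixed disk, by the proof of Lemma~\ref{l:lip}. They also miss a fixed small disk about $z_0$, on which $\Phi_{t,z}$ is large. On the annulus in between, $\Phi_{t,z}-\Phi_{t',z'}=O(|t-t'|+|z-z'|)$. So $V_t(z)$ is locally Lipschitz on $\Omega$.

Next, $V_t(z)$ is a critical value of $\Phi_{t,z}$. Indeed, $\Phi_{t,z}$ is a smooth proper map from $\C\setminus(\{z\}\cup\operatorname{supp}\mu)$ to $\R$. If $V_t(z)$ were a regular value, the downward gradient flow, cut off away from this level, would deform a nearly optimal loop into a loop on which $\Phi_{t,z}<V_t(z)$.

The critical points are the solutions $w$ of $z=w-t/g_0(w)$. By Sard's theorem, almost every $(t,z)$ is a regular value of the map $(t,w)\mapsto(t,w-t/g_0(w))$. The regular points of this map are covered by countably many open sets on which it has a smooth inverse $(t,w_i(t,z))$. So almost every point of $\Omega$ lies in one of the sets $\{V=\Psi_i\}$, where $\Psi_i(t,z):=\Phi_{t,z}(w_i(t,z))$. Since $w_i$ is a critical point,
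\[
\partial_t\Psi_i=-\log|w_i-z|,\qquad2\partial_z\Psi_i=\frac t{w_i-z}.
\]
Two locally Lipschitz functions have the same gradient a.e.\ on the set where they agree. Hence $\partial_tV_t=\log(|2\partial_zV_t|/t)$ a.e. By Lemma~\ref{l:tight} and Proposition~\ref{p:crit}, $V_t-(1-t)U_{\mu_t}$ is a.e.\ constant in $z$, so $2\partial_zV_t=g_t$. This proves \eqref{e:int}.

\smallskip\noindent\emph{Step 3: general $\mu$.}
Take finitely supported $\nu_m\to\mu$, with corresponding functions $g_t^m$, and fix $a,b$ and $r$. By Lemma~\ref{l:lip} and Step 2, along a subsequence
\[
|g_t^m(z)|\ge\frac a{2R}\qquad\text{a.e. on }[a,b]\times\D_r,
\]
with $R$ independent of $m$. By Step 1, $g_t^m\to g_t$ in $L^1(\D_r)$ for each $t$. The norms are uniformly bounded, so the convergence holds in $L^1([a,b]\times\D_r)$. The logarithm is Lipschitz on $[a/(2R),\infty)$, and therefore $\log|g_t^m|\to\log|g_t|$ in the same space. The left side of \eqref{e:int} converges in $L^1(\D_r)$ by Step 1. Thus \eqref{e:int} holds for $\mu$. This gives the first equation in \eqref{e:pde}, and applying $\Delta$ gives the second.
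\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rad}]
For rotationally invariant $\mu$ with $\int\log(1+|x|)\,d\mu<\infty$, O'Rourke \cite[Theorems 1 and 2]{O} proved that $\M(P_n^{(\lfloor tn\rfloor)})$ converges in probability to the stated law. By Theorem~\ref{t:iid}, that law is $\mu_t$. In general, apply this to the radial measure with quantile function $\min(F^{-1},R)$, let $R\to\infty$, and use the continuity in Theorem~\ref{t:pde}.
\end{proof}

\section{Questions}

\begin{enumerate}
\item Do the characteristic polynomials of $n^{-1/2}A_n$ follow the flow of the circular law when $A_n$ has general i.i.d.\ entries with mean zero and variance one? Proposition~\ref{p:core} applies to any sequence of polynomials, so only a substitute for \eqref{e:dens} is missing.
\item Suppose that after $\lfloor tn\rfloor$ derivatives the zeros are replaced by an i.i.d.\ sample from $\mu_t$. For which $\mu$ is the later evolution unchanged, so that $(\mu_t)_s=\mu_{t+s-ts}$? We have not proved any uniqueness statement for \eqref{e:pde}.
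\item Our argument uses compactness and gives no rate. How fast does $\M(P_n^{(\lfloor tn\rfloor)})$ approach $\mu_t$ when $\mu$ has a bounded density and compact support?
\end{enumerate}

\end{document}
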